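# The reflection principle in high codimension: $C^\infty$ suffices, and no fixed $C^k$ does

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $n\ge2$ and all finite $k$, we construct a non-rational proper holomorphic map from $\mathbb B^n$ to a higher-dimensional ball that is $C^k$ up to the boundary. Thus no finite boundary regularity independent of the codimension forces rationality. We also embed every smoothly bounded strictly pseudoconvex domain in $\mathbb C^n$, properly and $C^k$ up to the boundary, in a ball whose dimension depends only on $n$ and $k$. In the opposite direction, we prove that every $C^\infty$ CR map between real-analytic strictly pseudoconvex hypersurfaces is real-analytic at every point, in any codimension.

## 1. Introduction

The Lewy–Pinchuk–Webster reflection principle, in the general form given by Sukhov [Su], works as follows. One differentiates the boundary equation of a map in complex tangential directions and treats the conjugate variables as independent. If the resulting system has full rank, a condition Sukhov calls *Levi transversality*, one solves it and reflects. In high codimension the rank condition fails, and two long-standing problems arise. Neither is considered in [Su].

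### 1.1. Rationality under finite regularity

Let $f:\mathbb B^n\to\mathbb B^{N'}$ be a proper holomorphic map, with $N'>n\ge2$. Forstnerič [F2, Theorem 1.4] proved that $f$ is rational if it is $C^{N'-n+1}$ up to the boundary near one boundary point. It has been an open problem whether $C^2$, or any $C^k$ with $k$ independent of the codimension, is enough. The class $C^2$ suffices for $N'\le2n-2$ (Huang [Hu]) and for $N'=2n-1$ (Huang–Ji [HJ]). The class $C^3$ suffices for $N'\le n(n+1)/2$ (Huang–Ji–Xu [HJX]).

On the existence side, Løw [Lø] and Forstnerič [F1] embedded strictly pseudoconvex domains properly in balls, and the embeddings can be taken continuous up to the boundary. Dor [Do] found continuous non-rational maps $\mathbb B^n\to\mathbb B^{n+1}$, and Stensønes [St] constructed Hölder continuous proper maps. Smooth embeddings exist into perturbed spheres [HHMS], but generically not into spheres [F1]. To my knowledge, neither a non-rational map between balls nor a general embedding theorem was known even in class $C^1$.

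**Theorem 1.** For $n\ge2$ and $k\ge1$ there is an integer $N=N(n,k)$ with the following property. Let $D\subset\mathbb C^n$ be a bounded strictly pseudoconvex domain with $C^\infty$ boundary, and let $a\in C^\infty(\partial D)$ be positive. Then there is a holomorphic map $F:D\to\mathbb C^N$ of class $C^k(\overline D)$ such that $|F|^2=a$ on $\partial D$.

**Corollary 2.** Let $N=N(n,k)$.

(a) Every such $D$ has a proper holomorphic embedding in $\mathbb B^{N+n}$ that extends to a $C^k$ embedding of $\overline D$.

(b) There is a non-rational proper holomorphic embedding $\mathbb B^n\to\mathbb B^{N+n+1}$ of class $C^k(\overline{\mathbb B^n})$. It is not $C^\infty$ up to the boundary near any boundary point.

*Proof.* Take $f(z)=cz$ in (a) and $f(z)=(cz,ce^{z_1})$ in (b), with $c>0$ small. Apply Theorem 1 to $a=1-|f|^2$. The map $(f,F)$ is an embedding and has norm one on the boundary. By the maximum principle it maps the domain properly into the open ball. In (b) one component is transcendental, and the last assertion follows from Forstnerič's theorem quoted above. ∎

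The rationality problem therefore has a negative answer. Forstnerič's theorem also shows that $N(n,k)$ must tend to infinity with $k$.

### 1.2. Analyticity of smooth maps

The second problem is the conjecture that every $C^\infty$ CR map between real-analytic strictly pseudoconvex hypersurfaces $M\subset\mathbb C^n$ and $M'\subset\mathbb C^{N'}$, $n\geq 2$, extends holomorphically near every point (see [PS]). Forstnerič [F2] proved extension on a dense open set. Pinchuk and Sukhov [PS] proved the conjecture for $N'<2n$. Real-algebraic targets are treated in [MMZ]. Lamel and Mir [LM] proved that the Taylor series of the map converges at every point, which leaves the question whether the map equals the sum of that series.

**Theorem 3.** Let $M\subset\mathbb C^n$ be a real-analytic generic submanifold of finite type in the sense of Kohn and Bloom–Graham, for example a strictly pseudoconvex hypersurface with $n\ge2$. Let $M'\subset\mathbb C^{N'}$ be a real-analytic strictly pseudoconvex hypersurface. Then every $C^\infty$ CR map $f:M\to M'$ extends holomorphically to a neighborhood of each point of $M$.

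### 1.3. Method

For a map $F$ into a sphere, the differentiated equations of the reflection principle say that $F$ is orthogonal to its complex tangential derivatives. These equations do not control the directions orthogonal to a finite jet of $F$, where Levi transversality and its higher-order versions fail. We prove Theorem 1 by repeatedly adding localized holomorphic perturbations in exactly those directions (Lemma 8). The iteration is in the spirit of Nash [Na] and Källén [Kä], and the use of sums of peak functions follows [Lø, F1].

For Theorem 3 we polarize the target's defining function, as in [Su]. We put the map in one slot and the reflected sum of its Taylor series in the other. Positivity then replaces the rank condition.

Sections 2–5 prove Theorem 1. Section 6 is independent of them and proves Theorem 3.

## 2. Charts and norms

Fix $n,k,D,a$, and put
$$M=\partial D,\qquad m=4k+2,\qquad s=m+n.$$
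A constant is *universal* if it depends only on $n$ and $k$. The letter $C$ denotes universal constants, while $C_D$ may also depend on $D$ and $a$. The threshold in the phrase "for small $r$" may depend on $D$, $a$ and all previously fixed data. Vector-valued functions are measured in the Euclidean norm, and no constant in Lemmas 4 and 8 depends on the number of components. The Hermitian inner product is written $(\cdot,\cdot)$.

For $x=(\xi,t)\in\mathbb H=\mathbb C^{n-1}\times\mathbb R\cong\mathbb R^{2n-1}$ put
$$\Delta_rx=(r\xi,r^2t),\qquad |x|_H=\max(|\xi|,|t|^{1/2}),\qquad \langle x\rangle=(1+|\xi|^2+t^2)^{1/2}.$$
Then $|x|_H\le\langle x\rangle$. The weight $[\alpha]$ of a real multi-index counts each $\xi$-derivative once and each $t$-derivative twice.

### 2.1. Charts

Let $\rho$ be a defining function of $D$ that is strictly plurisubharmonic near $\overline D$. For $\zeta\in M$, let $H_\zeta$ be its complex Hessian, and choose an $H_\zeta$-orthonormal basis $(e_j)$ of the complex tangent space $T^c_\zeta M$. Define
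$$\xi_\zeta(z)=\big(H_\zeta(z-\zeta,e_j)\big)_{j=1}^{n-1},$$
$$w_\zeta(z)=-2\sum_j\rho_{z_j}(\zeta)(z_j-\zeta_j)-\sum_{j,l}\rho_{z_jz_l}(\zeta)(z_j-\zeta_j)(z_l-\zeta_l).$$
These are holomorphic coordinates near $\zeta$. Taylor's formula gives
$$\rho=-\operatorname{Re}w_\zeta+H_\zeta(z-\zeta,z-\zeta)+O(|z-\zeta|^3).$$
Hence, on a ball of fixed radius about $\zeta$,
$$\operatorname{Re}w_\zeta+\rho\ \ge\ \tfrac12H_\zeta(z-\zeta,z-\zeta)\ \ge\ \tfrac12|\xi_\zeta|^2. \tag{1}$$
In the new coordinates,
$$\rho=-\operatorname{Re}w+|\xi|^2+c_\zeta|w|^2+O(|(\xi,w)|^3). \tag{2}$$
Thus $M$ is locally a graph $w=\varphi_\zeta(\xi,t)+it$, where $\varphi_\zeta(x)=|\xi|^2+O(t^2+|x|^3)$. Let $\kappa_\zeta$ be the resulting parametrization of $M$ by a neighborhood of $0\in\mathbb H$.

The pairs consisting of $\zeta$ and a basis form a compact manifold, on which all these objects depend smoothly. So the charts have a uniform size, and they and their inverses have uniformly bounded derivatives. Fix one basis for each $\zeta$; no continuity of this choice is needed.

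Write $T=(T',T'')=\kappa_\zeta^{-1}\circ\kappa_z$ for a transition map. If $z$ is close enough to $\zeta$ and $y$ is close enough to $0$, depending on $D$, then
$$|\partial_\xi T'(0)|+|\partial_tT''(0)|+|\partial_\xi^2T''(0)|\le C,\qquad \tfrac12\le|\det DT(y)|\le2, \tag{3}$$
$$|\partial_\xi T''(0)|\le C|T(0)|_H. \tag{4}$$

Indeed, if $z=\zeta$, then for any two bases $T(\xi,t)=(U\xi,t)$ with $U$ unitary. So (3) follows by compactness.

For (4), note that $D\kappa_z(0)$ maps $\mathbb C^{n-1}\times\{0\}$ onto $T^c_zM$. Let $(v,v_n)$ be a vector of $T^c_zM$ in the coordinates centered at $\zeta$, and put $x=T(0)$. By (2), the equation $\partial\rho(v,v_n)=0$ gives
$$(\tfrac12-C_D|x|_H)|v_n|\le(|x|_H+C_D|x|_H^2)|v|.$$
So $|v_n|\le3|x|_H|v|$ for $z$ close to $\zeta$. Together with (3), this proves (4).

By (3), (4) and Taylor's formula, for small $y$,
$$|T'(y)-T'(0)|\le C|y|_H,\qquad |T''(y)-T''(0)|\le C\big(|T(0)|_H|y|_H+|y|_H^2\big).$$
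Here we have absorbed the remaining terms, which are at most $C_D|y|_H^2$ and $C_D|y|_H^3$ respectively. Consequently
$$|T(y)|_H\le C(|T(0)|_H+|y|_H),\qquad |T(0)|_H\le C(|T(y)|_H+|y|_H).$$
Put $d(z,\zeta)=|\kappa_\zeta^{-1}(z)|_H$, and $d(z,\zeta)=\infty$ if $z$ is outside the chart. Take $y=\kappa_z^{-1}(z')$ in the first inequality and $y=\kappa_z^{-1}(\zeta)$ in the second. We get a universal $K\ge1$ such that, for sufficiently close points,
$$d(z',\zeta)\le K\big(d(z',z)+d(z,\zeta)\big),\qquad d(z,\zeta)\le Kd(\zeta,z). \tag{5}$$
Fix $\sigma=\sigma(D)>0$ so small that (3)–(5) apply to all points within $d$-distance $10K^3\sigma$ of any given point.

### 2.2. Norms

Put $\Omega_r=\{|x|_H<\sigma/r\}$, a convex set, and $\kappa_{\zeta,r}=\kappa_\zeta\circ\Delta_r:\Omega_r\to M$. For functions $u$ on $M$ and $v$ on $\Omega_r$ or $\mathbb H$, define
$$\|u\|_{j,r}=\sup_{z\in M}\max_{|\alpha|\le j}|\partial^\alpha(u\circ\kappa_{z,r})(0)|,\qquad |v|_{j,p}=\sup_x\ \langle x\rangle^p\max_{|\alpha|\le j}|\partial^\alpha v(x)|.$$
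The norm $\|u\|_{j,r}$ is nondecreasing in $r$ and satisfies $\|uu'\|_{j,r}\le2^j\|u\|_{j,r}\|u'\|_{j,r}$. For $r\le1$ and $j\le s$,
$$C_D^{-1}r^{2j}\|u\|_{C^j(M)}\le\|u\|_{j,r}\le C_D\|u\|_{C^j(M)}. \tag{6}$$
Functions with compact support in a chart are extended by zero.

**Lemma 4.** There are universal $b,C_0\ge1$ such that, for small $r$, there is a set $\Lambda_r\subset M$ of at most $C_Dr^{-2n}$ points with the following properties for all $j\le s$.

(i) The sets $\kappa_{\zeta,r}(\{|x|_H<1\})$, $\zeta\in\Lambda_r$, cover $M$.

(ii) $|u\circ\kappa_{\zeta,r}|_{j,-b}\le C_0\|u\|_{j,r}$ for every $\zeta\in M$.

(iii) If the functions $v_\zeta$ have compact support in $\Omega_r$, then
$$\Big\|\sum_{\zeta\in\Lambda_r}v_\zeta\circ\kappa_{\zeta,r}^{-1}\Big\|_{j,r}\le C_0\max_\zeta|v_\zeta|_{j,b}.$$

*Proof.* Choose $\Lambda_r$ maximal subject to $d(\zeta,\zeta')\ge r/K$ for all ordered pairs of distinct points. Maximality and (5) give (i).

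Let $Q(\zeta,\tau)=\{z:d(z,\zeta)<\tau\}$. In the chart $\kappa_\zeta$, its volume is a universal multiple of $\tau^{2n}$. By (5), the sets $Q(\zeta,r/(2K^3))$, $\zeta\in\Lambda_r$, are disjoint. If $1\le R\le\sigma/r$, those with $d(z,\zeta)<Rr$ lie in $Q(z,2K^2Rr)$. Comparing volumes in the chart $\kappa_z$ by means of (3), we get
$$\#\{\zeta\in\Lambda_r:d(z,\zeta)<Rr\}\le CR^{2n}.$$
Compactness of $M$ now gives the bound on $\#\Lambda_r$. Dyadic summation gives
$$\sum_{\zeta\in\Lambda_r,\ d(z,\zeta)<\sigma}\langle\kappa_{\zeta,r}^{-1}(z)\rangle^{-2n-1}\le C. \tag{7}$$

Let $z=\kappa_{\zeta,r}(x)$ and $T_r=\kappa_{\zeta,r}^{-1}\circ\kappa_{z,r}=\Delta_{1/r}\circ T\circ\Delta_r$. Then $T_r(0)=x$ and
$$\partial^\alpha T_r'(0)=r^{[\alpha]-1}\partial^\alpha T'(0),\qquad \partial^\alpha T_r''(0)=r^{[\alpha]-2}\partial^\alpha T''(0).$$
For $1\le|\alpha|\le s$, the terms with a positive power of $r$ are at most $1$ when $r$ is small. The others are controlled by (3) and (4). Hence $|\partial^\alpha T_r(0)|\le C\langle x\rangle$.

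Also $|\det DT_r(0)|=|\det DT(0)|\ge\frac12$. By Cramer's rule and the chain rule, the derivatives of $T_r^{-1}$ at $x$ of order at most $s$ are bounded by a universal polynomial in $\langle x\rangle$.

It follows that, for any $u$, the $j$-jet of $u\circ\kappa_{z,r}$ at $0$ and the $j$-jet of $u\circ\kappa_{\zeta,r}$ at $x$ bound each other up to a factor $C\langle x\rangle^{b'}$, with $b'$ universal. Take $b=b'+2n+1$. Then (ii) is immediate, and (iii) follows from (7). ∎

Fix the universal integers $p=2b+s+n$ and $P=p+s+1$, taking $b$ to be an integer.

## 3. Positive functions as sums of localized squares

We use the following theorem of Quillen and Catlin–D'Angelo [Qu, CD]: *a real polynomial on $\mathbb C^n$ that is strictly positive on the unit sphere agrees on the sphere with $|h|^2$, for some holomorphic polynomial map $h$ into some $\mathbb C^\ell$.*

The Cayley map
$$\mathcal C(\xi,w)=\Big(\frac{2\xi}{1+w},\frac{1-w}{1+w}\Big)$$
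takes $\{\operatorname{Re}w=|\xi|^2\}$ diffeomorphically onto the unit sphere minus a point. For a holomorphic polynomial map $h:\mathbb C^n\to\mathbb C^\ell$, put
$$g^h(\xi,w)=(1+w)^{-P}h(\mathcal C(\xi,w)),\qquad \hat g^h(\xi,t)=g^h(\xi,|\xi|^2+it).$$
Every derivative of $g^h$ is $(1+w)^{-P}$ times a polynomial in $\xi/(1+w)$ and $1/(1+w)$. On $\{\operatorname{Re}w\ge|\xi|^2/2\}$ we have $|1+w|\ge\langle(\xi,\operatorname{Im}w)\rangle$. Therefore, on that set,
$$|\partial^\gamma g^h(\xi,w)|\le C_{h,\gamma}\langle(\xi,\operatorname{Im}w)\rangle^{-P}. \tag{8}$$

**Lemma 5.** Given $B,\eta>0$, there are an integer $\ell$ and a finite set $\mathcal H$ of polynomial maps $\mathbb C^n\to\mathbb C^\ell$, depending only on $n,k,B,\eta$, with the following property. If $\beta\ge0$ is supported in $\{|x|_H\le2\}$ and $\|\beta\|_{C^{m+1}}\le B$, then
$$\big|\,|\hat g^h|^2-\beta\,\big|_{m,b}<\eta\quad\text{for some }h\in\mathcal H.$$

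*Proof.* By Arzelà–Ascoli, these functions $\beta$ form a totally bounded set for $|\cdot|_{m,b}$. So it suffices to approximate a single $\beta$ arbitrarily well; a common $\ell$ is then obtained by adding zero components.

With $w=|\xi|^2+it$, write $|1+w|^{2P}\beta=\tilde\beta\circ\mathcal C$. Since $\beta$ has compact support, $\tilde\beta$ is a nonnegative $C^{m+1}$ function on the whole sphere. Approximate it in $C^m$ by a real polynomial that is strictly positive on the sphere, and write that polynomial there as $|h|^2$. Then
$$|\hat g^h|^2-\beta=|1+w|^{-2P}\,(|h|^2-\tilde\beta)\circ\mathcal C.$$
Its derivatives of order at most $m$ are bounded by $C\langle x\rangle^{m-2P}\||h|^2-\tilde\beta\|_{C^m}$. Since $2P\ge m+b$, the lemma follows. ∎

Put $\lambda=a^{-1/2}$ and
$$\mathcal A=\{\lambda f|_M:\ f\text{ holomorphic near }\overline D\}.$$
Fix $\psi\in C_c^\infty(\mathbb C^n)$ equal to $1$ near $0$. Take its support so small that, for every $\zeta$, (1) holds on the support of $\psi(\cdot-\zeta)$ and this support meets $M$ inside $Q(\zeta,\sigma/2)$. Define the *packet*
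$$g^h_{\zeta,r}(z)=\frac{\lambda(z)}{\lambda(\zeta)}\,\psi(z-\zeta)\,g^h\Big(\frac{\xi_\zeta(z)}r,\frac{w_\zeta(z)}{r^2}\Big),\qquad z\in M.$$

**Lemma 6.** Fix $h$. The following hold uniformly in $\zeta\in M$.

(a) $|\hat g^h|_{s,p}<\infty$, and $|g^h_{\zeta,r}\circ\kappa_{\zeta,r}-\hat g^h|_{s,p}\to0$ as $r\to0$.

(b) There is $u$ with $g^h_{\zeta,r}-u\in\mathcal A^\ell$ and $\|u\|_{C^s(M)}\le C_{D,h}r^{2P}$.

*Proof.* (a) Let $\varphi_{\zeta,r}=r^{-2}\varphi_\zeta\circ\Delta_r$. In the chart $\kappa_{\zeta,r}$, the packet equals $g^h(\xi,\varphi_{\zeta,r}(x)+it)$ times a scalar factor. That factor has $C^s$ norm at most $C_D$, and it tends to $1$ in $C^s$ on compact sets. Also $\varphi_{\zeta,r}\to|\xi|^2$ in $C^s$ on compact sets. So the packet tends to $\hat g^h$ in $C^s$ on compact sets.

On the support of the packet, $\varphi_{\zeta,r}\ge|\xi|^2/2$ by (1). Since $d\varphi_\zeta(0)=0$, we have $|\partial^\alpha\varphi_{\zeta,r}|\le C_D\langle x\rangle$ for $1\le|\alpha|\le s$. By (8), both the packet and $\hat g^h$ are bounded in $|\cdot|_{s,P-s}$, independently of $r$ and $\zeta$. As $P-s=p+1$, local convergence implies convergence in $|\cdot|_{s,p}$.

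(b) Choose $c>0$ small and let $D'=\{\rho<c\}$, a bounded pseudoconvex neighborhood of $\overline D$. By (1), we may assume $\operatorname{Re}w_\zeta\ge c$ on $D'\cap\operatorname{supp}d\psi(\cdot-\zeta)$. On that set,
$$g^h\Big(\frac{\xi_\zeta}r,\frac{w_\zeta}{r^2}\Big)=\frac{r^{2P}}{(r^2+w_\zeta)^P}\ h\Big(\frac{2r\xi_\zeta}{r^2+w_\zeta},\frac{r^2-w_\zeta}{r^2+w_\zeta}\Big).$$
So $\omega=g^h(\xi_\zeta/r,w_\zeta/r^2)\,\bar\partial\psi(\cdot-\zeta)$ is a smooth $\bar\partial$-closed form on $D'$, and each of its derivatives is $O(r^{2P})$.

Hörmander's theorem [Hö] gives $v$ with $\bar\partial v=\omega$ and $\|v\|_{L^2(D')}\le C_D\|\omega\|_{L^2(D')}$. Interior elliptic estimates give $\|v\|_{C^s(\overline D)}\le C_{D,h}r^{2P}$. By (1), the map $\psi(\cdot-\zeta)g^h(\xi_\zeta/r,w_\zeta/r^2)-v$ is smooth near $\overline D$, and it is holomorphic there by construction. Take $u=\lambda v|_M/\lambda(\zeta)$. ∎

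The next lemma shows that shrinking the scale by a factor $\theta$ reduces the error by a factor $\theta^{m-1}$.

**Lemma 7.** There are universal $\theta\in(0,\frac14]$, $\ell$ and $A$ such that the following holds for small $r$, with $\varepsilon=\theta^{m-1}$. Let $e\in C^m(M)$ satisfy $e\ge\frac14$ and $\|e\|_{m,r/\theta}\le2$. Then there are smooth maps $g_\zeta,u_\zeta:M\to\mathbb C^\ell$, for $\zeta\in\Lambda_r$, with $g_\zeta$ compactly supported in $\kappa_{\zeta,r}(\Omega_r)$, such that
$$\Big\|e-\sum_\zeta|g_\zeta|^2\Big\|_{m,r}\le\frac\varepsilon6,\qquad |g_\zeta\circ\kappa_{\zeta,r}|_{s,p}\le A, \tag{9}$$
$$g_\zeta-u_\zeta\in\mathcal A^\ell,\qquad \|u_\zeta\|_{s,r}\le C_Dr^{2P}. \tag{10}$$
The threshold for $r$ does not depend on $e$.

*Proof.* In this proof the constants $C$, $C_1$ and $B$ do not depend on $\theta$.

Fix a smooth $\chi\ge0$ supported in $\{|x|_H<2\}$ and equal to $1$ on $\{|x|_H\le1\}$. By Lemma 4, $W=\sum_\zeta\chi\circ\kappa_{\zeta,r}^{-1}$ satisfies $W\ge1$ and $\|W\|_{s,r}\le C$. Hence the functions $\chi_\zeta=\chi/(W\circ\kappa_{\zeta,r})$ satisfy
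$$\|\chi_\zeta\|_{C^s}\le C,\qquad \sum_\zeta\chi_\zeta\circ\kappa_{\zeta,r}^{-1}=1.$$

We have $e\circ\kappa_{\zeta,r}=e\circ\kappa_{\zeta,r/\theta}\circ\Delta_\theta$. By Lemma 4(ii) at scale $r/\theta$, the derivatives of this function of order exactly $m$ are at most $C\theta^m$ on $\{|x|_H\le2\}$. Its Taylor polynomial $\Pi_\zeta$ of degree $m-1$ at $0$ therefore satisfies
$$\|e\circ\kappa_{\zeta,r}-\Pi_\zeta\|_{C^m(\{|x|_H\le2\})}\le C\theta^m.$$
If $\theta$ is below a universal bound, then $\beta_\zeta=\chi_\zeta\Pi_\zeta$ is nonnegative. The coefficients of $\Pi_\zeta$ are bounded by $2$, so $\|\beta_\zeta\|_{C^{m+1}}\le B$ with $B$ universal. Lemma 4(iii) gives
$$\Big\|e-\sum_\zeta\beta_\zeta\circ\kappa_{\zeta,r}^{-1}\Big\|_{m,r}\le C\theta^m.$$

Apply Lemma 5 with $\eta=\theta^m$. Choose $h_\zeta\in\mathcal H$ for $\beta_\zeta$, and put $g_\zeta=g^{h_\zeta}_{\zeta,r}$. Since $\mathcal H$ is finite, Lemma 6(a) gives, for small $r$,
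$$\big|\,|g_\zeta\circ\kappa_{\zeta,r}|^2-\beta_\zeta\big|_{m,b}\le2\theta^m,\qquad |g_\zeta\circ\kappa_{\zeta,r}|_{s,p}\le A:=1+\max_{h\in\mathcal H}|\hat g^h|_{s,p}.$$
By Lemma 4(iii), $\|e-\sum|g_\zeta|^2\|_{m,r}\le C_1\theta^m$.

Now fix a universal $\theta\le\frac14$ that satisfies the earlier bound and $C_1\theta\le\frac16$. Then $\mathcal H$, $\ell$ and $A$ are universal, and (9) holds. Lemma 6(b) and (6) give (10). ∎

## 4. Placing a packet orthogonally to a jet

The number of packets tends to infinity as $r\to0$, but they must all fit into one fixed $\mathbb C^N$. We place each packet orthogonally to a jet of the map already constructed. This removes all dependence on the low-order derivatives of that map, which are large. A pigeonhole argument then makes the remaining interaction small.

Let $\nu$ be the number of multi-indices $\alpha$ in $2n-1$ variables with $|\alpha|<s$.

**Lemma 8.** Let $L\ge1$ be an integer and $N=\nu+\ell L$. Let $\Psi:\Omega_r\to\mathbb C^N$ be smooth, with
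$$|\partial^\alpha\Psi(x)|\le A'\langle x\rangle^b\quad\text{for }|\alpha|=s.$$
Let $g:\Omega_r\to\mathbb C^\ell$ be smooth and compactly supported, with $|g|_{s,p}\le A$. Then there is a complex linear isometry $U:\mathbb C^\ell\to\mathbb C^N$ such that
$$|(Ug,\Psi)|_{m,b}\le CAA'L^{-1/2}.$$

*Proof.* Let $E$ be the complex span of the vectors $\partial^\alpha\Psi(0)$, $|\alpha|<s$. Since $\dim E\le\nu$, there are isometries $U_1,\dots,U_L:\mathbb C^\ell\to E^\perp$ with mutually orthogonal ranges.

Let $V$ be $\Psi$ minus its Taylor polynomial of degree $s-1$ at $0$. Since $\Omega_r$ is convex, $|\partial^\gamma V(x)|\le CA'\langle x\rangle^{b+s}$ for $|\gamma|\le s$. The Taylor polynomial takes values in $E$, so
$$c_i:=\langle x\rangle^b(U_ig,\Psi)=\big(U_i(\langle x\rangle^bg),V\big).$$
For any vectors $v,v'$, Bessel's inequality gives $\sum_i|(U_iv,v')|^2\le|v|^2|v'|^2$. By the Leibniz rule,
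$$\sum_{i=1}^L\sum_{|\alpha|\le s}|\partial^\alpha c_i(x)|^2\le C(AA')^2\langle x\rangle^{2(2b+s-p)}=C(AA')^2\langle x\rangle^{-2n}.$$
The right side is integrable on $\mathbb R^{2n-1}$. Hence some $i$ satisfies $\|c_i\|_{H^s(\mathbb R^{2n-1})}\le CAA'L^{-1/2}$. Since $s-m=n>(2n-1)/2$, the Sobolev inequality gives the same bound for $\|c_i\|_{C^m}$. Take $U=U_i$ and divide by $\langle x\rangle^b$. ∎

## 5. Proof of Theorem 1

**Constants.** Take $\theta,\varepsilon,\ell,A$ from Lemma 7, and put
$$A_1=C_0A+1,\qquad A'=2C_0A_1.$$
Choose $L$ so large that the bound in Lemma 8 is at most $\varepsilon/(12C_0)$, and put $N=\nu+\ell L$. All these numbers are universal.

Finally, choose $r_0\le1$ small, depending on $D$ and $a$, and put $r_q=\theta^qr_0$. None of the smallness conditions on $r_0$ below depends on $q$.

**Induction.** We construct $G_1,G_2,\ldots\in\mathcal A^N$ such that, with $F_q=\sum_{j=1}^q\varepsilon^{(j-1)/2}G_j$,
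$$\|G_j\|_{s,r_j}\le A_1\quad(1\le j\le q),\qquad \big\|1-|F_q|^2-\varepsilon^q\big\|_{m,r_q}\le\tfrac12\varepsilon^q. \tag{11}$$
For $q=0$ this holds with $F_0=0$. Assume (11) for $q$, and put
$$r=r_{q+1},\qquad \Phi=\varepsilon^{-q/2}F_q,\qquad e=\varepsilon^{-q}(1-|F_q|^2)-\varepsilon.$$
Since $\varepsilon\le\frac14$, we have $e\ge\frac14$ and $\|e\|_{m,r/\theta}\le2$. Apply Lemma 7. List $\Lambda_r$ as $\zeta_1,\dots,\zeta_J$, and write $g_i,u_i$ for the corresponding maps.

*Step 1: top-order derivatives of $\Phi$.* For $j\le q$, put $\mu=q+1-j$. Then $\kappa_{\zeta,r}=\kappa_{\zeta,r_j}\circ\Delta_{\theta^\mu}$, and the coefficient of $G_j$ in $\Phi$ is $\varepsilon^{-\mu/2}$. For $|\alpha|=s$ and $x\in\Omega_r$, Lemma 4(ii) gives
$$|\partial^\alpha(\Phi\circ\kappa_{\zeta,r})(x)|\le C_0A_1\langle x\rangle^b\sum_{\mu\ge1}(\theta^s\varepsilon^{-1/2})^\mu\le C_0A_1\langle x\rangle^b, \tag{12}$$
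because $\theta^s\varepsilon^{-1/2}\le\theta\le\frac14$.

*Step 2: placing the packets.* We choose isometries $U_1,\dots,U_J:\mathbb C^\ell\to\mathbb C^N$ one at a time. Put $S_0=0$ and $S_i=\sum_{l\le i}U_lg_l$. Whatever the choices, (9) and Lemma 4(iii) give
$$\|S_i\|_{s,r}\le C_0A. \tag{13}$$
By (12), (13) and Lemma 4(ii), the map $\Psi=(\Phi+S_{i-1})\circ\kappa_{\zeta_i,r}$ satisfies the hypothesis of Lemma 8. So we can choose $U_i$ with
$$\big|(U_ig_i,\Phi+S_{i-1})\circ\kappa_{\zeta_i,r}\big|_{m,b}\le\frac{\varepsilon}{12C_0}.$$
Expanding the square one packet at a time gives
$$|\Phi+S_J|^2-|\Phi|^2-\sum_i|g_i|^2=2\operatorname{Re}\sum_i(U_ig_i,\Phi+S_{i-1}).$$
By Lemma 4(iii), the right side has $\|\cdot\|_{m,r}$-norm at most $\varepsilon/6$. With (9), this gives
$$\big\|e+|\Phi|^2-|\Phi+S_J|^2\big\|_{m,r}\le\varepsilon/3. \tag{14}$$

*Step 3: holomorphic correction.* Put $u=\sum_iU_iu_i$ and $G_{q+1}=S_J-u$. By (10) and the bound on $\#\Lambda_r$,
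$$G_{q+1}\in\mathcal A^N,\qquad \|u\|_{s,r}\le C_Dr^{2P-2n}.$$
For small $r_0$, (13) gives $\|G_{q+1}\|_{s,r}\le A_1$.

By (11), (13) and monotonicity of the norms,
$$\|\Phi+S_J\|_{m,r}\le3A_1\varepsilon^{-q/2}\le3A_1r^{-m}.$$
Since $2P>2n+m$, it follows that for small $r_0$
$$\big\||\Phi+G_{q+1}|^2-|\Phi+S_J|^2\big\|_{m,r}\le C_Dr^{2P-2n-m}\le\varepsilon/6. \tag{15}$$
Finally, $F_{q+1}=\varepsilon^{q/2}(\Phi+G_{q+1})$, so
$$1-|F_{q+1}|^2-\varepsilon^{q+1}=\varepsilon^q\big(e+|\Phi|^2-|\Phi+G_{q+1}|^2\big).$$
By (14) and (15), its $\|\cdot\|_{m,r}$-norm is at most $\frac12\varepsilon^{q+1}$. This completes the induction.

**Convergence.** Since $m=4k+2$, we have $\varepsilon^{1/2}=\theta^{2k+1/2}$. By (6) and (11),
$$\|\varepsilon^{(j-1)/2}G_j\|_{C^k(M)}\le C_DA_1\varepsilon^{-1/2}r_0^{-2k}\,\theta^{j/2}.$$
So $F_q$ converges in $C^k(M)$, and by (11) the limit has norm one at every point.

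Write $F_q=\lambda f_q|_M$ with $f_q$ holomorphic near $\overline D$. Then $f_q|_M$ converges in $C^k(M)$. The complex vector fields
$$X_j=\frac{\partial}{\partial z_j}-\frac{\rho_{z_j}}{\sum_l|\rho_{z_l}|^2}\sum_l\rho_{z_l}\frac{\partial}{\partial\bar z_l}$$
are tangent to $M$ and act as $\partial/\partial z_j$ on holomorphic functions. By the maximum principle, $\|f\|_{C^k(\overline D)}\le C_D\|f\|_{C^k(M)}$ for all $f$ holomorphic near $\overline D$.

Hence $f_q$ converges in $C^k(\overline D)$ to a map $F$ that is holomorphic in $D$. On $M$ we have $|F|^2=\lambda^{-2}=a$. ∎

## 6. Proof of Theorem 3

In this section $M$, $M'$ and $f$ are as in Theorem 3, and $z_0\in M$. Let $\rho=(\rho_1,\dots,\rho_d)$ be real-analytic defining functions of $M$ near $z_0$. We may assume $d\ge1$. We use three published results.

1. **Lamel–Mir [LM].** A formal holomorphic map sending a real-analytic generic submanifold of finite type into a real-analytic strictly pseudoconvex hypersurface is convergent.
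2. **Tumanov [Tu]; see also [BER].** Since $M$ has finite type at $z_0$, the map $f$ extends holomorphically to a wedge $\mathcal W=\{z\in\mathcal U:\rho(z)\in\Gamma\}$, continuously up to the edge $M\cap\mathcal U$. Here $\mathcal U$ is a neighborhood of $z_0$, and $\Gamma\subset\mathbb R^d$ is a nonempty open convex cone.
3. **Pinchuk [Pi].** A holomorphic function on a connected wedge vanishes identically if it is continuous up to the generic edge and vanishes on a nonempty open subset of the edge.

The Taylor series of the smooth CR map $f$ at $z_0$ is the restriction to $M$ of a formal holomorphic map [BER, §1.7]. This formal map sends $M$ into $M'$. By result 1, it converges to a holomorphic germ $F$. Thus $F(M)\subset M'$ near $z_0$, and $f-F|_M$ vanishes to infinite order at $z_0$. Shrink $\mathcal U$ so that $F$ is defined on it and $\mathcal W$ is connected. We must show that $f=F$.

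We need a local Hopf lemma of the type proved in [BR, HK].

**Lemma 9.** Let $h$ be holomorphic on $\{|\tau|<2\delta,\ \operatorname{Im}\tau>0\}$ and continuous up to the diameter. Suppose that on the diameter $h$ is $C^\infty$, vanishes to infinite order at $0$, and satisfies $\operatorname{Re}h\ge0$. Then $\operatorname{Re}h=0$ on $(-\delta,\delta)$.

*Proof.* Since its boundary values are smooth, $h$ is smooth up to the open diameter. By the Cauchy–Riemann equations, all its derivatives vanish at $0$. So for every $j$, the function $h(\tau)(\delta/\tau)^{2j}$ is continuous on the closed upper half-disc of radius $\delta$. Cauchy's theorem gives
$$0\le\int_{-\delta}^{\delta}\operatorname{Re}h(\tau)\,(\delta/\tau)^{2j}\,d\tau\le\pi\delta\max_{|\tau|=\delta,\ \operatorname{Im}\tau\ge0}|h(\tau)|.$$
The right side does not depend on $j$. Letting $j\to\infty$ proves the claim. ∎

**Polarization.** Choose a real-analytic strictly plurisubharmonic defining function $\rho'(u,\bar u)$ of $M'$ near $f(z_0)$. Its polarization satisfies $\rho'(v,\bar u)=\overline{\rho'(u,\bar v)}$. Consider Calabi's diastasis
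$$\rho'(u,\bar u)+\rho'(v,\bar v)-2\operatorname{Re}\rho'(u,\bar v).$$
It equals
$$\int_0^1\!\!\int_0^1\sum_{j,l}\rho'_{j\bar l}\big(v+t(u-v),\ \bar v+t'(\bar u-\bar v)\big)(u_j-v_j)\overline{(u_l-v_l)}\,dt\,dt'.$$
For $u,v$ near $f(z_0)$, the matrix in the integrand is close to a fixed positive definite matrix. Hence there is $c>0$ such that
$$-\operatorname{Re}\rho'(u,\bar v)\ge c|u-v|^2\qquad\text{for }u,v\in M'\text{ near }f(z_0). \tag{16}$$

**Half-discs.** Let $X:(\mathbb R^{2n-d},0)\to(M,z_0)$ be a real-analytic parametrization, extended holomorphically. For $y\in\mathbb R^{2n-d}$ put $\gamma_y(\tau)=X(\tau y)$. Since $\rho\circ\gamma_y$ vanishes for real $\tau$,
$$\rho(\gamma_y(\tau))=\operatorname{Im}\tau\,\big(d\rho_{z_0}(i\,dX_0y)+O(|\tau|)\big).$$
Because $M$ is generic, the linear map $y\mapsto d\rho_{z_0}(i\,dX_0y)$ is onto $\mathbb R^d$. So there are a nonempty bounded open set $Y\subset\mathbb R^{2n-d}$ and $\delta>0$ such that $\gamma_y$ maps $\{|\tau|<2\delta,\ \operatorname{Im}\tau>0\}$ into $\mathcal W$ for all $y\in Y$.

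**Reflection.** After decreasing $\delta$, define for $y\in Y$
$$h(\tau)=-\rho'\Big(f(\gamma_y(\tau)),\ \overline{F(\gamma_y(\bar\tau))}\Big).$$
The second argument is holomorphic on the whole disc, because $F$ is holomorphic on a full neighborhood of $z_0$. Thus $h$ is holomorphic on the upper half-disc and continuous up to the diameter, where it is smooth.

For real $\tau$, both $f(\gamma_y(\tau))$ and $F(\gamma_y(\tau))$ lie in $M'$. By (16) and the mean value inequality,
$$\operatorname{Re}h(\tau)\ge c\,|(f-F)(\gamma_y(\tau))|^2,\qquad |h(\tau)|\le \mathrm{const}\cdot|(f-F)(\gamma_y(\tau))|.$$
The second inequality shows that $h$ vanishes to infinite order at $0$ along the diameter. Lemma 9 and the first inequality give $f=F$ on $\gamma_y((-\delta,\delta))$.

Hence $f=F$ on $X(\frac\delta2Y)$, a nonempty open subset of $M\cap\mathcal U$. By result 3, $f=F$ on $\mathcal W$, and by continuity on $M\cap\mathcal U$. So $F$ is the required holomorphic extension. ∎

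**Remark.** By Corollary 2(b), the hypothesis $C^\infty$ in Theorem 3 cannot be replaced by any $C^k$ with $k$ independent of the codimension, even for spheres and even if one asks for extension at only one point. We do not estimate $N(n,k)$ from above. Nor do we decide whether finite smoothness depending on the codimension suffices in Theorem 3.
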